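\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\pH}{{}^p\!H}
\newcommand{\Nil}{\mathit{Nil}}
\newcommand{\md}{\text{-mod}}
\DeclareMathOperator{\tr}{tr}

\title[Perverse sheaves and skein categories]{Twisted perverse sheaves on $Bun_n$ correspond to modules over the skein category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a smooth projective complex curve, $Bun_n$ be the stack of rank $n$ bundles on $C$, and $w\in\C^*$ be a number that is not a root of unity. We consider $w$-twisted perverse sheaves on $Bun_n$ whose singular support lies in the global nilpotent cone. We prove that they form the category of modules over the $GL_n$ skein category of the surface underlying $C$, at $q=w^n$. The same holds for $PGL_n$-bundles and the $SL_n$ skein category. This is the abelian form of the quantum Betti geometric Langlands conjecture for these groups, in every genus.
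\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the work of Nadler and Zaslow \cite{NZ}, \cite{Nadler}, Lagrangian branes in $T^*X$ can be described by constructible sheaves on $X$. For a compact complex manifold $X$, Jin \cite{Jin} proved that exact holomorphic branes give perverse sheaves, by computing local Morse groups as Floer cohomology with small test branes. So perverse sheaves form the abelian category in which holomorphic branes live, and one would like to know what this category is.

The case that motivates much of the subject is the one where $X$ is the stack of bundles on a curve, so that $T^*X$ is the space of Higgs bundles. Here Kapustin--Witten \cite{KW} and Gukov--Witten \cite{GW} predict that branes in the presence of a $B$-field are modules over a quantized character variety. Ben-Zvi and Nadler \cite{BZN} formulated this for sheaves as the \emph{quantum Betti geometric Langlands conjecture}. One side consists of twisted sheaves on $Bun_G$ with nilpotent singular support. The other side is the quantum character variety of the dual group \cite{BZBJ}, that is, the category of modules over its skein category \cite{Cooke}.

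In this paper we prove this correspondence for perverse sheaves, for $G=GL_n$ and $PGL_n$. Let $C$ be a connected smooth projective curve of any genus $g$, let $n\geq 2$, and let $w\in \C^*$ not be a root of unity. Let $\sL$ be the line bundle with fiber $\det RHom(\M,\M)$ at a bundle $\M$. We write $Perv^w_{\Nil}$ for the category of perverse sheaves twisted by $\sL$ with monodromy $w$, whose singular support consists of nilpotent Higgs fields. As usual in the Betti theory, stalks may have infinite dimension. Let $Sk_{GL_n}(C)$ and $Sk_{SL_n}(C)$ be the skein categories of the oriented surface $C$ at $q=w^n$ (see Appendix \ref{skein} for the normalization). Our main result is:

\begin{thm}\label{main}
There are equivalences of abelian categories
$$Perv^w_{\Nil}(Bun_{GL_n})\simeq Sk_{GL_n}(C)\md,\qquad Perv^w_{\Nil}(Bun_{PGL_n})\simeq Sk_{SL_n}(C)\md.$$
\end{thm}

In particular, the categories on the left depend only on the topology of $C$. The equivalence is given by local Morse groups. Let $\Omega$ be the canonical bundle of $C$. Let $x_0$ be the bundle $\Omega^{n-1}\oplus\cdots\oplus\Omega\oplus\mathcal{O}$ with its tautological nilpotent Higgs field. This is the point where the Hitchin section meets the nilpotent cone.

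\begin{cor}\label{algebra}
The endomorphism algebra of the local Morse group functor at $x_0$ on $Perv^w_{\Nil}(Bun_{PGL_n})$ is the $SL_n$ skein algebra of $C$.
\end{cor}

For $n=2$ this is the Kauffman bracket skein algebra, up to the usual signs.

The untwisted geometric Langlands conjecture is proved in \cite{GLC}. The preprint \cite{OAI} treats the de Rham quantum conjecture at irrational level. That statement compares two categories of twisted $\mathcal{D}$-modules and does not involve skein categories. In genus one, the two sides of Theorem \ref{main} can be analyzed by Springer theory; see \cite{LN} and \cite{GJV}. We know of no earlier case with $g\geq2$ and $n\geq 2$. The conjecture of \cite{BZN} also predicts an equivalence of dg categories, which we do not prove. We work with sheaves throughout and do not use Floer theory.

We now describe the two parts of the proof.

\subsection{Microlocal geometry}
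We use the chain of Fourier transforms that Laumon \cite{Laumon} introduced, following Drinfeld, to construct Hecke eigensheaves; see also \cite{FGV}. It turns a sheaf on the stack of rank $n$ sheaves with a section into a sheaf on the stack $\Y_1$ of rank one sheaves with a section. For generic $w$ there are no Hecke operators other than the central ones, so we rely on estimates of singular supports.

There are two main points. The first is Proposition \ref{regular}: both the vanishing of a twisted sheaf and the nilpotence of its singular support can be tested on generically regular Higgs fields in a bounded family. The part about vanishing is analogous to theorems of F{\ae}rgeman--Raskin \cite{FR} and Bogdanova \cite{Bog}. The second is a descent argument with local Morse groups (Proposition \ref{equiv}), which takes the place of the vanishing theorem used in \cite{FGV}.

\subsection{Skein calculations}
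The stack $\Y_1$ contains a configuration space of $m$ points on $C$. We show that the sheaves obtained there are exactly the modules over a quotient $H_m$ of the framed braid group algebra of $C$. Locally this is a Betti form of the theory of mirabolic $\mathcal{D}$-modules of Gan--Ginzburg \cite{GG}, Finkelberg--Ginzburg \cite{FG} and Bellamy--Ginzburg \cite{BG}. A related Floer-theoretic appearance of surface Hecke algebras is in \cite{HTY}. What we add is that coming from rank $n$ amounts to the skein relation $\Lambda^{n+1}=0$.

The skein category is a limit of the algebras $H_m$. To compare different $m$, we identify Whittaker coefficients with local Morse groups in families. This idea is due to Nadler--Taylor \cite{NT} and \cite{FR}, and the Higgs bundles involved are of the kind studied by Hausel--Hitchin \cite{HH}.

\subsection{Organization}
Background is collected in two appendices: Appendix \ref{micro} lists the facts (A1)--(A4) from microlocal sheaf theory, and Appendix \ref{skein} defines the skein categories, the algebras $H_m$ and the functors $R:H_{m+n}\md\to H_m\md$. Section \ref{twisted} treats twisted sheaves. Section \ref{fourier} contains the Fourier transforms and the estimates. Section \ref{rankone} computes the category on $\Y_1$. Section \ref{proof} proves the main theorem.

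\section{Twisted sheaves and their singular supports}\label{twisted}

\subsection{Twisted sheaves}
Let $\sL$ be a line bundle on a smooth stack $\mathcal{X}$, and let $\mathcal{K}_w$ be the rank one local system on $\C^*$ with monodromy $w$. A \emph{twisted sheaf} gives a sheaf on each chart with a trivialization of $\sL$, and multiplying the trivialization by a unit $u$ tensors this sheaf with $u^*\mathcal{K}_w$. We write $Perv(\mathcal{X})$ for twisted perverse sheaves.

\begin{lemma}\label{exchange}
Let $F$ be a twisted sheaf on $\mathcal{X}$.

(1) If some $\Gm\subset Aut(x)$ acts nontrivially on $\sL_x$, then the stalk and costalk of $F$ at $x$ vanish.

(2) Let $\Gm$ act on $E=Y\times\C^a$ by scaling the second factor. Let $[E/\Gm]\to\mathcal{X}$ be a smooth map such that $\Gm$ acts nontrivially on $\sL$ along $Y\times 0$. Write covectors on $E$ as $(z,v,\xi)$, with $z\in T^*Y$ and $v\in\C^a$. If $(z,0,\xi)\in SS(F|_E)$, then $(z,v,0)\in SS(F|_E)$ for some $v\neq0$.
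\end{lemma}

\begin{proof}
(1) If $\sL$ has weight $d$ on $B\Gm$, a nonzero twisted local system there forces $w^d=1$.

(2) After shrinking $Y$, trivialize $\sL$ by a homogeneous section. Then $F|_E$ is conic, and it vanishes on $Y\times0$ by (1). Let $S\subset\C^a$ be the unit sphere and $b:Y\times S\times\mathbb{R}\to E$ the proper map $(y,v,t)\mapsto(y,tv)$. We have $F|_E=b_*(F|_{Y\times S}\boxtimes\C_{(0,\infty)})$. By \cite[5.4.1, 5.4.4]{KS}, $(z,v,0)\in SS(F|_{Y\times S})$ for some $v\in S$. The claim follows since $F|_E$ is conic.
\end{proof}

\subsection{From bundles to coherent sheaves}
Fix a degree $e$. Let $Bun_n\subset Coh_n$ denote the stacks of bundles and of coherent sheaves of rank $n$ and degree $e$. A covector at $\M$ is a Higgs field $\theta:\M\to\M\otimes\Omega$. The nilpotent ones form a closed conic Lagrangian $\Nil$ \cite{Laumon2}. Let $d(\theta)$ be the degree of the minimal polynomial of $\theta$ at the generic point of $C$. We call $\theta$ \emph{regular} if $d(\theta)=n$.

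If $\M'$ is a direct summand of $\M$ of rank $n'$ and degree $e'$, then by Riemann--Roch the scalars on $\M'$ act on $\sL_\M$ with weight
\begin{equation}\label{weight}
2(ne'-n'e).
\end{equation}
Choose a quasi-compact open $U_0\subset Bun_n$ containing every bundle whose consecutive Harder--Narasimhan slopes differ by at most $2g-2$.

In the statements below, words in square brackets are to be either included or omitted throughout.

\begin{lemma}\label{bounded}
(1) For every open $U\supset U_0$, the restriction $Perv(Coh_n)\to Perv(U)$ is an equivalence.

(2) Let $F\in Perv(Coh_n)$. If $SS(F)$ has a [non-nilpotent] point, then it has a [non-nilpotent] point over $U_0$.

(3) If $SS(F)$ has a regular [non-nilpotent] point over an open set $U$, then it has one over $U\cap Bun_n$.
\end{lemma}

\begin{proof}
Any $\M\notin U_0$ is a sum $\M'\oplus\M''$ with $Hom(\M'',\M')=Ext^1(\M',\M'')=0$ and with (\ref{weight}) nonzero. Indeed, take $\M''$ to be the torsion if there is any, and otherwise the part of the Harder--Narasimhan filtration above a large gap. So (1) follows from Lemma \ref{exchange}(1).

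Let $Y$ be a chart around the pair $(\M',\M'')$, and let $E\to Y$ be the vector bundle with fiber $Ext^1(\M'',\M')$. The map $E\to Coh_n$ is smooth since $Ext^1(\M',\M'')=0$. A Higgs field on $\M$ is block triangular. It gives a covector $(z,0,\xi)$, where $z$ records the diagonal blocks. If it lies in $SS(F)$, Lemma \ref{exchange}(2) gives a point $(z,v,0)$ of $SS(F)$. This is a Higgs field on a nonsplit extension of $\M''$ by $\M'$ which preserves $\M'$ and has the same diagonal blocks. So it is nilpotent exactly when the first one is. The new sheaf has fewer endomorphisms, so after finitely many steps we reach $U_0$. This proves (2).

When $\M''$ is the torsion, the step does not change the Higgs field at the generic point of $C$. It also stays in $U$, since the new sheaf specializes to the old one. This proves (3).
\end{proof}

Let $\mathcal{C}=Perv^w_{\Nil}(Bun_n)$. By the lemma, we may regard objects of $\mathcal{C}$ as perverse sheaves on $Coh_n$ with singular support in $\Nil$.

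\section{Laumon's Fourier transforms}\label{fourier}

\subsection{Sheaves with a section}
Fix a line bundle $A$ and put $A_j=A\otimes\Omega^j$. For $0\leq k\leq n$, let $Coh_k$ be the stack of sheaves $\M_k$ of rank $k$ and degree $e-\sum_{j=k}^{n-1}\deg A_j$. On it we use the line bundle $\sL(\M_k\oplus A_k\oplus\cdots\oplus A_{n-1})$. The points of $Coh_0$ are torsion sheaves of length
$$m=e-n\deg A-n(n-1)(g-1).$$

Call a sheaf \emph{good} if it has no nonzero map to any of $A_0,\dots,A_n$. Quotients and extensions of good sheaves are good. By Riemann--Roch the slopes of their quotient bundles are bounded below, so good sheaves of given rank and degree form a bounded family.

For $1\leq k\leq n$, let $\Y_k$ be the stack of exact sequences
$$0\to A_{k-1}\xrightarrow{s_k}\M_k\xrightarrow{\pi}\M_{k-1}\to0.$$
The line bundles pulled back from $Coh_k$ and $Coh_{k-1}$ agree. The stack $\Y_k$ is smooth, with tangent complex $RHom(\M_{k-1},\M_k)[1]$. So a point of $\Z_k=T^*\Y_k$ is such a sequence together with a map $\phi:\M_k\to\M_{k-1}\otimes\Omega$. The projection $\rho:\Y_n\to Coh_n$ pulls back $\theta$ to $\pi\theta$. It is smooth over good sheaves, of relative dimension $r=\chi(\M_n\otimes A_{n-1}^{-1})$.

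Given a point of $\Z_k$, put
\begin{equation}\label{up}
\M_{k+1}=\{(a,b)\in\M_k\oplus(\M_k\otimes\Omega):\phi a=\pi b\},
\end{equation}
with $\pi(a,b)=a$ and $\phi(a,b)=b$. This identifies $\Z_k$ with the open part of $\Z_{k+1}$ where $\phi s_{k+1}$ is injective, and there $s_k=\phi s_{k+1}$. So we have open embeddings $\Z_1\subset\cdots\subset\Z_n$.

We call the system $(\M_j,\pi,\phi)$ a \emph{ladder}. We also regard a Higgs sheaf as a ladder, with all terms equal, $\pi=1$ and $\phi=\theta$. The construction (\ref{up}) preserves exact sequences.

Let $x\in\Z_n$. At the generic point of $C$, lift $\phi$ to an endomorphism $\tilde\theta$ of $\M_n$. The span of the vectors $\tilde\theta^js_n$, $j\geq0$, does not depend on the lift. Let $d(x)$ be its dimension, and let $Q(x)$ be the corresponding torsion-free quotient of $\M_n$. Then $x\in\Z_k$ if and only if $d(x)>n-k$. If $d(x)=n-k$, then $Q(x)$ is $\M_k$ modulo torsion. It inherits a Higgs field, which makes it a quotient ladder of $x$.

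\begin{prop}\label{Phi}
There is an exact functor $\Phi:Perv(\Y_n)\to Perv(\Y_1)$ with
$$SS(\Phi G)=SS(G)\cap\Z_1.$$
It is essentially surjective, and every subobject of $\Phi G$ comes from a subobject of $G$.
\end{prop}

\begin{proof}
Let $\mathcal{E}_k$ be the stack of all maps $A_{k-1}\to\M_k$. It contains $\Y_k$ as an open substack. On an affine chart of $Coh_k$, represent $RHom(\M_k,A_k)$ by a complex of bundles $V_0\to V_1$. Then $\Y_{k+1}$ becomes $[V_1/V_0]$, and by Serre duality $\mathcal{E}_k$ becomes $\ker(V_1^*\to V_0^*)$.

Sheaves on these spaces that come from the stacks are monodromic, because the scalars act on $\M_k$. By (A2), the Fourier--Sato transform exchanges invariance under $V_0$ with support in the kernel. It commutes with smooth base change and is unaffected by adding an acyclic complex. So it defines an equivalence $Perv(\Y_{k+1})\simeq Perv(\mathcal{E}_k)$. Let $\Phi_k$ be this equivalence followed by restriction to $\Y_k$, and put $\Phi=\Phi_1\cdots\Phi_{n-1}$. Restriction to an open set is essentially surjective and lifts subobjects, so the same holds for $\Phi$.

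It remains to see that $T^*V_1\cong T^*V_1^*$ induces (\ref{up}); compare \cite{Laumon}. In terms of cochains, a covector on either side is a triple $(s_k,\xi,\psi)$. Here $\xi$ is a cocycle for an extension of $\M_k$ by $A_k$, and $\psi$ is a cochain in $RHom(\M_k,\M_k\otimes\Omega)$ bounding $s_k\circ\xi$. On $\Y_{k+1}$ it is the map $(s_k,\psi)$ out of the extension, and on $\Y_k$ it is the map $\pi\psi$. These two maps are related by (\ref{up}). The two tautological one-forms differ by $d\langle s_k,\xi\rangle$, as they do for $T^*V_1\cong T^*V_1^*$. Signs play no role, since singular supports here are invariant under rescaling $s_k$ and $\phi$.
\end{proof}

Over good $\M_k$ we may take $V_0=0$. There $\mathcal{E}_k$ is smooth and $T^*\mathcal{E}_k=\Z_{k+1}$.

\subsection{Pulling back along $\rho$}
The map $\rho$ is not smooth everywhere, so we need the estimate (A3). We apply it in charts $Y\to Coh_n$ and $Y'\to Y\times_{Coh_n}\Y_n$.

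\begin{lemma}\label{estimate}
Let $F$ be a twisted sheaf on $Coh_n$ and $x=(\M,s,\phi)\in SS(\rho^*F)$. Let $\theta_i\in SS(F)$ be a sequence as in (A3).

(1) We have $d(\theta_i)\geq d(x)$ for large $i$.

(2) If the $\theta_i$ are nilpotent and $Q(x)$ is good, then the sequence is bounded. Every limit point is a nilpotent $\theta$ with $\pi\theta=\phi$.
\end{lemma}

\begin{proof}
Let $c\in C$ be a general point, and trivialize $\Omega$ and the universal sheaf near $c$. Evaluation at $c$ of a Higgs field, or of a map $\phi$, extends to a fiberwise linear map on $T^*Y$, respectively $T^*Y'$. These extensions are compatible with pull-back, modulo the linear equations that cut out $T^*Coh_n$ in $T^*Y$. In (A3), the norm of $\theta_i$ times the distance between the two base points tends to zero. So changing the base point alters each of these linear functions by a quantity tending to zero. It follows that
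$$\theta_i(c)=\tilde\theta_i+v_i\otimes u_i,$$
where $v_i\to s(c)$, the matrices $\tilde\theta_i$ converge to a lift $\tilde\theta$ of $\phi(c)$, and the $u_i$ are linear forms. The vector $v_i$ generates the same subspace under $\theta_i(c)$ and under $\tilde\theta_i$. So (1) follows by semicontinuity.

For (2), suppose that $|\theta_i|\to\infty$ along a subsequence. We may assume that $\theta_i/|\theta_i|$ converges. The limit is a nonzero Higgs field killed by $\pi$, so it is $s\circ u$ for a nonzero $u:\M\to A_n$. Then $u_i/|\theta_i|\to u(c)$. Since $\theta_i$ is nilpotent,
\begin{equation}\label{charpoly}
y^n=\det(y-\tilde\theta_i)\Big(1-\sum_{j\geq0}u_i(\tilde\theta_i^jv_i)\,y^{-j-1}\Big).
\end{equation}
So each sequence $u_i(\tilde\theta_i^jv_i)$ is bounded, and $u(c)$ kills every $\tilde\theta^js(c)$. This holds for general $c$. Hence $u$ factors through $Q(x)$, which contradicts goodness.
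\end{proof}

\subsection{Regular covectors}

\begin{prop}\label{regular}
There is a quasi-compact open $U\subset Bun_n$ with the following property. For every $F\in Perv(Coh_n)$, if $SS(F)$ has a [non-nilpotent] point, then it has a regular [non-nilpotent] point over $U$.
\end{prop}

\begin{proof}
By Lemma \ref{bounded}(2),(3) and induction, it suffices to prove this claim: for each quasi-compact open $U'\subset Coh_n$ and each $d<n$ there is a quasi-compact open $U''$, independent of $F$, such that if $SS(F)$ has a [non-nilpotent] point $(\M,\theta)$ over $U'$ with $d(\theta)=d$, then it has a [non-nilpotent] point $\theta'$ over $U''$ with $d(\theta')>d$. Put $k=n-d$.

Let $y$ be the tautological section of $\Omega$ on $T^*C$. Call a ladder \emph{null} if $y\pi-\phi$ is surjective away from the zero section of $T^*C$. By (\ref{up}), this does not depend on the level $j$. Quotients and extensions of null ladders are null. A Higgs sheaf is null exactly when it is nilpotent, and then so is its pull-back to $\Z_n$.

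\smallskip
Step 1. \emph{Choice of a section.}
Over $K=\C(C)$, write $\M_K=V'\oplus V''$ as a sum of $\theta$-stable subspaces, with $V'$ cyclic of dimension $d$. There is a nonzero $\theta$-linear map $h:V'\to V''$. For $f\in K$, the graph of $fh$ is cyclic of dimension $d$. The degree of the corresponding saturated subsheaf tends to $-\infty$ as $\deg f\to\infty$, because a ratio of two Pl\"ucker coordinates is a fixed nonzero multiple of $f$.

Hence for $A=\mathcal{O}(-jp)$ with $j$ large, $\M$ is good and has a section $s$ such that $x^{(0)}=(\M,s,\pi\theta)$ satisfies
\begin{equation}\label{state}
d(x)=d,\qquad Q(x)\text{ is good},\qquad \mathrm{slope}\,Q(x)>e/n.
\end{equation}
If $\theta$ is not nilpotent, we also make $s$ vanish at a point where $\theta$ has a nonzero eigenvalue. Then $x^{(0)}$ is not null. These conditions are constructible and persist when $j$ grows. By Noetherian induction, a single $A$ works for all $(\M,\theta)$ over $U'$.

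Put $G=\pH^0(\rho^*F[r])$. Since $\rho$ is smooth over $\M$, we have $x^{(0)}\in SS(G)$.

\smallskip
Step 2. \emph{Reversing an extension.}
Let $x\in SS(G)$ satisfy (\ref{state}), and write $0\to x^\circ\to x\to Q\to 0$ for the exact sequence of ladders, with $Q=Q(x)$. Then $\M_k=Q\oplus\T$ with $\T$ torsion, and $s_k$ lands in $\T$. We view $x$ as a covector on $\mathcal{E}_k$. It lies in the singular support of the Fourier transform of $\Phi_{k+1}\cdots\Phi_{n-1}G$.

Let $Y$ be a chart around $(Q,\T,s_k)$. Let $E\to Y$ classify extensions $0\to Q\to\M_k'\to\T\to0$ together with a lift of $s_k$. It is a vector bundle, with fiber an extension of $Ext^1(\T,Q)$ by $Hom(A_{k-1},Q)$. The map $E\to\mathcal{E}_k$ is smooth since $Ext^1(Q,\T)=0$. The scalars on $Q$ induce the scaling of $E$, and they act nontrivially on $\sL$ by (\ref{weight}) and (\ref{state}).

Write $x=(z,0,\xi)$. Lemma \ref{exchange}(2) gives $x'=(z,v,0)\in SS(G)$ with $v\neq0$. The $\Gm$-orbits of $x$ and $x'$ tend to $(z,0,0)$ from opposite directions. An equivariant family of ladders over $\mathbb{A}^1$ is a filtered ladder. So $(z,0,0)$ is $Q\oplus x^\circ$, and there is an exact sequence
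$$0\to Q\to x'\to x^\circ\to0.$$

The sheaf $\M_k'$ is good. If $d(x')=d$, then the lift of $s_k$ is torsion, so $v\neq0$ means that the extension $\M'_k$ does not split. In that case $Q$ embeds in $Q(x')$ as a Higgs sheaf, with nonzero torsion cokernel. So $x'$ again satisfies (\ref{state}), and $\M'_k$ has less torsion. After finitely many steps we obtain $x^{(0)},\dots,x^{(l)}\in SS(G)$ with $d(x^{(l)})>d$.

\smallskip
Step 3. \emph{Conclusion.}
The sheaf $\M_n$ of $x^{(l)}$ is an extension of a good sheaf in $Coh_k$ by $A_k,\dots,A_{n-1}$. Such sheaves lie in a quasi-compact open $U''$ depending only on $A$. By Lemma \ref{estimate}(1), there are $\theta_i\in SS(F)$ over $U''$ with $d(\theta_i)>d$.

Suppose that $\theta$ is not nilpotent but all these $\theta_i$ are. The sheaf $Q(x^{(l)})$ is good, so by Lemma \ref{estimate}(2), $x^{(l)}$ is the pull-back of a nilpotent $\theta'$. On the subladder $Q(x^{(l-1)})$, the difference between $\theta'$ and the given Higgs field is a map to $A_n$, so it vanishes. Hence $Q(x^{(l-1)})$ is nilpotent, and so are its Higgs subsheaves $Q(x^{(i)})$ for $i<l$. The two exact sequences of Step 2 now show that $x^{(i)}$ is null whenever $x^{(i+1)}$ is. Since $x^{(l)}$ is null and $x^{(0)}$ is not, this is a contradiction.
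\end{proof}

\section{Computation of the category on $\Y_1$}\label{rankone}

Let $\Lambda\subset\Z_1$ be the set of points whose image in $\Z_n$ is the pull-back of a nilpotent Higgs field. Let $\cP\subset Perv(\Y_1)$ consist of the objects with singular support in $\Lambda$. By (A1), it is closed under subquotients.

\subsection{The local model}
Let $\Delta\subset C$ be a disc with coordinate $z$, and trivialize $A$ on it. The open part of $\Y_1$ where $\M_0$ is supported in $\Delta$ is the stack of triples $(V,X,\xi)$. Here $V=H^0(\M_0)$, the operator $X$ is multiplication by $z$, and $\xi\in V^*$. Explicitly, $\M_1=V\oplus\mathcal{O}s_1$ with $z\cdot v=Xv+\xi(v)s_1$. Such open sets cover $\Y_1$.

A covector is given by $\phi(v)=Yv$ and $\phi(s_1)=\eta\in V$, subject to
$$[X,Y]=\eta\otimes\xi.$$
Up to sign, it is the one-form $\tr(Y\,dX)+d\xi(\eta)$. Two matrices whose commutator has rank at most one are simultaneously triangular \cite{Gur}. Hence $\xi(f(X,Y)\eta)=\tr(f(X,Y)[X,Y])=0$ for every noncommutative polynomial $f$.

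\begin{lemma}\label{Lambda}
In this model, $\Lambda=\{Y\text{ is nilpotent},\ \xi Y^n=0\}$. A point of $\Lambda$ comes from a unique nilpotent Higgs field.
\end{lemma}

\begin{proof}
The ladder is $\M_j=V\oplus\mathcal{O}s_1\oplus\cdots\oplus\mathcal{O}s_j$, with
$$z\cdot v=Xv+\sum_{i=1}^j\xi(Y^{i-1}v)s_i,\quad \phi(v)=Yv,\quad\phi(fs_{i+1})=fs_i,\quad \phi(fs_1)=f(X)\eta.$$
The same formulas define a $\C$-linear map $\theta^\circ:\M_n\to\M_n$. It commutes with $z$ on $\bigoplus\mathcal{O}s_i$, and $[z,\theta^\circ]v=\xi(Y^nv)s_n$. Every Higgs field lifting $\phi$ has the form $\theta=\theta^\circ+s_n u$, for a $\C$-linear map $u:\M_n\to\mathcal{O}$.

Since $\eta$ is a torsion element, $\theta$ is generically a companion matrix with entries $u(s_i)$. If $\theta$ is nilpotent, these vanish. Linearity over $\mathcal{O}$ then gives $u|_V=-\xi Y^n(z-X)^{-1}$. This is holomorphic on $\Delta$ only if $\xi Y^n=0$. So $\theta=\theta^\circ$, which is nilpotent exactly when $Y$ is. The converse is clear, and by uniqueness the local lifts glue over $C$.
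\end{proof}

The divisors $D$, with $\M_1=A(D)$, form an open substack $Sym^mC\subset\Y_1$. It is the locus where $\xi$ is cyclic for $X$. Let $Conf_m\subset Sym^mC$ be the reduced divisors.

Put $\mathcal{J}=A_0\oplus\cdots\oplus A_{n-1}$ and $\T=\M_0$. Up to a constant factor,
$$\sL=\det RHom(\mathcal{J},\T)\otimes\det RHom(\T,\mathcal{J})\otimes\det RHom(\T,\T).$$
In the local model the three factors are $(\det V)^n$, $(\det V)^n$ and the determinant of the complex $\mathrm{ad}X:End(V)\to End(V)$. So $\sL=(\det V)^{2n}$.

On $Conf_m$ we have $\T=\bigoplus_{x\in D}A_x\otimes T_xC$. The three factors are then the powers $\frac{n(n+1)}{2}$, $\frac{n(n-1)}{2}$ and $-1$ of $\bigotimes_{x\in D}T_xC$. So
$$\sL|_{Conf_m}=\bigotimes_{x\in D}(T_xC)^{n^2-1}.$$
Thus a twisted local system on $Conf_m$ is a representation of the framed braid group in which a full turn of one frame acts by $w^{n^2-1}$.

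Let $x_i$ be the eigenvalues of $X$, and let $v_i$ be the eigenvectors with $\xi(v_i)=1$. Put $\tau_0=(v_1\wedge\cdots\wedge v_m)^{2n}$ and $\delta=\prod_{i<j}(x_i-x_j)^2$. The frames $\partial_z$ give the section
\begin{equation}\label{frame}
\tau=\pm\,\tau_0\,\delta^{-1}
\end{equation}
of $\sL$, where $\pm\delta$ is the determinant of $\mathrm{ad}X$ on off-diagonal matrices. Also $\tau_0\delta^{-n}=(\xi\wedge\xi X\wedge\cdots\wedge\xi X^{m-1})^{-2n}$ extends to a trivialization of $\sL$ on $Sym^m\Delta$.

\subsection{Perverse sheaves and Hecke algebras}
For $1\leq N\leq\infty$, let $\cP_{m,N}$ be the category of twisted perverse sheaves on the local model with singular support in $\{Y\text{ nilpotent},\ \xi Y^N=0\}$. Let $\mathcal{H}_m$ be the Hecke algebra of the symmetric group, with relation
\begin{equation}\label{hecke}
(\sigma-w^{n-1})(\sigma+w^{-n-1})=0.
\end{equation}
It is semisimple. Its simple modules are indexed by partitions of $m$, with $\sigma=w^{n-1}$ on the partition $(m)$.

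\begin{prop}\label{local}
Restriction to $Conf_m$ identifies $\cP_{m,N}$ with the category of $\mathcal{H}_m$-modules whose simple constituents have at most $N$ rows.
\end{prop}

\begin{proof}
Step 1. \emph{Counting simple objects.}
On the singular support we have $\tr(YX^j)=0$ for all $j$. In particular, our sheaves are locally constant along the scaling of $X$, and we may take $\Delta=\C$. The Fourier--Sato transform in $X$ identifies $\cP_{m,N}$ with the twisted equivariant perverse sheaves on the space of pairs $(Y,\xi)$ with $Y$ nilpotent and $\xi Y^N=0$.

There are finitely many orbits, classified in \cite{AH}. They are represented by
$$V^*=\bigoplus_i\C[y]/(y^{\mu_i+\nu_i}),\qquad \xi=\sum_i y^{\nu_i},$$
for pairs of partitions with $|\mu|+|\nu|=m$. The condition $\xi Y^N=0$ says $\mu_1\leq N$.

If $\xi$ lies in a proper direct summand of $V^*$, the orbit carries no twisted local system, by Lemma \ref{exchange}(1). This happens unless $\mu_1>\cdots>\mu_l>0$ and $\nu_1>\cdots>\nu_l\geq0$, where $l$ is the number of blocks. Indeed, otherwise some component of $\xi$ is zero, or is the image of another component under a map between blocks.

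In the remaining case, a map from block $j$ to block $i\neq j$ sends $y^{\nu_j}$ into $(y^{\nu_i+1})$. So the stabilizer is unipotent, and the orbit carries a unique irreducible twisted local system. These pairs $(\nu\,|\,\mu-1)$ are the Frobenius coordinates of the partitions of $m$, and $\mu_1$ is the number of rows. Hence the number of simple objects of $\cP_{m,N}$ is the number of partitions of $m$ with at most $N$ rows.

\smallskip
Step 2. \emph{Restriction is fully faithful.}
Decompose $(V,X,\xi)$ into generalized eigenspaces $(V_i,X_i,\xi_i)$, and stratify by the orbits of $(X_i-x_i,\xi_i)$. Our singular supports annihilate the group orbits and the motions of the eigenvalues $x_i$. So they are unions of closures of conormal bundles of strata.

Suppose that the conormal bundle of a stratum occurs. Every traceless $Y_i$ commuting with $X_i$ is conormal, hence nilpotent. So $X_i$ is a single Jordan block. Take a basis with $(X_i-x_i)e_j=e_{j+1}$, in which $\xi_i$ is zero or $e_j^*$. If $0<j<\dim V_i$, then the traceless part of the projection onto $\langle e_1,\dots,e_j\rangle$, with $\eta=e_{j+1}$, is conormal and not nilpotent. So each $\xi_i$ is zero or cyclic.

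Now let $S$ be a stratum that is open in the support of a nonzero object. By Lemma \ref{exchange}(1) all $\xi_i$ are cyclic on $S$. Passing to a subquotient, we may assume that the support is $\overline S$. Suppose that $a=\dim V_i\geq2$ for some $i$, and let $S'$ be the stratum where $\xi_i=e_a^*$ is replaced by $e_{a-1}^*$. Then $S\cup S'$ is smooth and open in $\overline S$, and the conormal bundle of $S'$ does not occur. So our object is a nonzero twisted local system on $S\cup S'$. Letting $\xi_i$ run over $\langle e_{a-1}^*,e_a^*\rangle- 0$ modulo scalars gives a map $\mathbb{P}^1\to S\cup S'$ on which $\sL$ has nonzero degree. This is impossible, since $w$ is not a root of unity. So $S=Conf_m$.

Thus no nonzero object is supported off $Conf_m$, and every object is an intermediate extension from $Conf_m$. So restriction is fully faithful, and its image is closed under subobjects.

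\smallskip
Step 3. \emph{Two points.}
For $m=2$ there are two simple objects: $L_1$, with $\xi Y=0$, and $L_2$, from the open orbit. Over $Sym^2\Delta$ we have $\eta=0$ and $Y\in\C[X]$, so $\xi Y=0$ forces $Y=0$. Hence $L_1$ is a local system there. By (\ref{frame}), $\tau$ is $\delta^{n-1}$ times a trivialization on $Sym^2\Delta$. So the half twist $\sigma$ acts on $L_1$ by $w^{n-1}$.

The open orbit is $\{h\neq0\}$, where $h=\det(\xi,\xi Y)$. Consider the Fourier transform of the extension by zero of its local system. In the trivialization $\tau_0$, its stalk at $X=\mathrm{diag}(x,-x)$, $\xi=(1,1)$ is, up to shift,
$$R\Gamma_c\big(\{Y\text{ nilpotent}: h\neq0,\ \Re\tr(XY)\leq0\},\,(h^{2n})^*\mathcal{K}_w\big).$$
The part $\tr(XY)=0$ contributes nothing, since scaling $Y$ has nontrivial monodromy. The rest is the product of a punctured half plane with the level set $\tr(XY)=-1$. On this level set,
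$$Y=a\begin{pmatrix}1&t\\-t^{-1}&-1\end{pmatrix},\qquad a=-\frac1{2x},\qquad h=a(t+t^{-1}-2),\qquad t\in\C^*-\{1\}.$$
Its cohomology has dimension one. So by Step 2 this Fourier transform is simple and equals $L_2$.

The half twist turns $x$ by the angle $\pi$ and then exchanges the basis vectors. The first operation makes $h^{2n}$ wind $-n$ times, and the second acts by $t\mapsto t^{-1}$. The invariants of this involution are the cohomology of $\C^*$, with coordinate $t+t^{-1}-2$, in a nontrivial local system. So they vanish, and the involution acts by $-1$. Together with (\ref{frame}), this shows that $\sigma$ acts on $L_2$ by $-w^{-n-1}$.

Any object has a finite filtration whose quotients are multiples of $L_1$ or $L_2$. So it splits into two generalized eigenspaces for $\sigma$. After Fourier transform, each of them is an intermediate extension from one orbit, and so is a multiple of $L_i$. This proves (\ref{hecke}) for $m=2$.

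\smallskip
Step 4. \emph{Identifying the partitions.}
Fixing $m-m'$ of the points in general position is a noncharacteristic restriction $\cP_{m,N}\to\cP_{m',N}$. So (\ref{hecke}) holds for all $m$. By Steps 1 and 2, $\cP_{m,N}$ consists of the modules with constituents in some set $S_{m,N}$ of partitions, and this set has the expected cardinality. These sets increase with $N$ and are closed under removing boxes.

The set $S_{N+1,N}$ omits exactly one partition $\kappa$, and no member of any $S_{m,N}$ contains $\kappa$. By counting, it suffices to show that $\kappa=(1^{N+1})$. For $N=1$ this is Step 3. For $N\geq2$, induction shows that $\kappa$ has at least $N$ rows. If $\kappa=(2,1^{N-1})$, then the only possible member of $S_{m,N}$ with at least $N$ rows is $(1^m)$. This contradicts the count for $m=N+2$.
\end{proof}

\begin{cor}\label{global}
Restriction to $Conf_m$ is an equivalence $\cP\simeq H_m\md$.
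\end{cor}

\begin{proof}
By Lemma \ref{Lambda} and Proposition \ref{local}, the objects of $\cP$ are the intermediate extensions of those twisted local systems which satisfy (\ref{hecke}) and $\Lambda^{n+1}=0$ in every disc.
\end{proof}

\subsection{Removing determinants}
We use the notation of Appendix \ref{skein}.

\begin{lemma}\label{det}
There is a constant $c=c(n,g)\geq n$ such that $RN\neq0$ for every nonzero $H_m$-module $N$ with $m>c$.
\end{lemma}

\begin{proof}
Suppose $RN=0$. Among the partitions $\lambda$ with $N(V_\lambda)\neq0$, choose the one whose sequence of column heights $a_1\geq a_2\geq\cdots$ is lexicographically largest. All heights are less than $n$. So if $m\geq n^2$, there is $i<n$ with $a_i=a_{i+1}=a>0$. Consider
$$E=N(\Lambda^{a_1}\otimes\cdots\otimes\Lambda^{a_{i+1}}\otimes V^{\otimes m'})\neq0.$$

In the product of $\Lambda^{a_{i+1}}$ with any other factor, only the summand of highest weight contributes to $E$. Indeed, the other summands produce only partitions with lexicographically larger column heights. So moving $\Lambda^{a_{i+1}}$ once around another factor acts by a power of $w$. For each of the $m'$ factors $V$, this power is $w^{2(n-a)}$. Likewise the exchange $\sigma$ of $\Lambda^{a_i}$ and $\Lambda^{a_{i+1}}$ acts by a scalar whose square is $w^{2a(n-a)}$.

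Let $\alpha,\beta$ move $\Lambda^{a_{i+1}}$ along a standard pair of dual loops of the surface. The surface braid group has the relation $\sigma^{-1}\alpha\sigma^{-1}\beta=\beta\sigma^{-1}\alpha\sigma$ \cite{Bel}. So the commutator of $\alpha$ and $\beta$ acts by the scalar $\sigma^{2}$.

Finally, the loop of $\Lambda^{a_{i+1}}$ around all other factors is a product of $g$ such commutators and $\pm(2g-2)$ turns of its frame. Hence $w^{2(n-a)m'}=w^b$, with $|b|$ bounded in terms of $n$ and $g$. Since $a<n$, this bounds $m'$, and hence $m$.
\end{proof}

For a line bundle $A$ and a reduced divisor $D$, let $x(A,D)$ be the bundle $A_{n-1}\oplus\cdots\oplus A_1\oplus A_0(D)$ with the nilpotent Higgs field given by $A_{i+1}=A_i\otimes\Omega$.

Let $P=p_1+\cdots+p_j$ be reduced and disjoint from $D$, with $nj+\deg D=m$. The Higgs bundle $x(A(P),D)$ with the section $A_{n-1}\to A_{n-1}(P)$ defines a point $y(P,D)\in\Lambda$.

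\begin{lemma}\label{cluster}
The points $y(P,D)$ are smooth points of $\Lambda$. For $N\in\cP$, the local system $\mu_N$ of (A4) along these points is
$$(P,D)\mapsto N(\textstyle\det\text{ at the points of }P,\ V\text{ at the points of }D).$$
The identification is natural in $N$, and is locally canonical up to a scalar.
\end{lemma}

\begin{proof}
Near the divisor $nP+D$, both $\Y_1$ and $\Lambda$ are products of local models. At a point of $D$ we have $\xi\neq0$, and there $\Lambda$ is the zero section. At $p_i$, the operator $X$ is scalar, $\eta=0$, and $(Y,\xi)$ lies in the open orbit, where $\xi Y^{n-1}\neq0$. There $\Lambda$ is the conormal bundle of that orbit. This gives smoothness.

By Proposition \ref{local}, $N$ is locally a sum of external products of simple objects with multiplicity spaces. The only simple object of $\cP_{n,n}$ that is not in $\cP_{n,n-1}$ is the one attached to the open orbit. It has partition $(1^n)$, and its local Morse group at our point has dimension one. So $\mu_N$ is the multiplicity space of $(1^n),\dots,(1^n)$.
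\end{proof}

\section{Proof of the main theorem}\label{proof}

\subsection{The functor $W_A$}
Enlarge the quasi-compact set $U$ of Proposition \ref{regular} so that it contains $U_0$ and the bundles underlying all $x(A',D)$ of degree $e$ with $\deg D\leq c$. Now take $\deg A$ so negative that every $\M\in U$ is good, and the sections of $\M\otimes A_{n-1}^{-1}$ take arbitrary values at any two distinct points. Let $\mathcal{U}\subset\Z_1$ be the open set where $\M_n\in U$.

By Lemmas \ref{det} and \ref{cluster},
\begin{equation}\label{test}
N\in\cP,\quad SS(N)\cap\mathcal{U}=\emptyset\quad\Longrightarrow\quad N=0.
\end{equation}

Let $F\in\mathcal{C}$. Since $Q(x)=0$ on $\Z_1$, Lemma \ref{estimate}(2) shows that every $\Phi\,\pH^i(\rho^*F[r])$ lies in $\cP$. For $i\neq0$ it vanishes by (\ref{test}), since $\rho$ is smooth over $U$. So we have an exact functor
$$W_A:\mathcal{C}\to\cP,\qquad W_A(F)=\Phi\,G(F),\qquad G(F)=\pH^0(\rho^*F[r]).$$

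\begin{prop}\label{equiv}
The functor $W_A$ is an equivalence.
\end{prop}

\begin{proof}
Over a chart of $U$, the map $\rho$ is a vector bundle with the zero section removed. The scalars act trivially on $\sL$, so our sheaves descend to the associated $\mathbb{P}^{r-1}$-bundle. We denote its projection by $\bar\rho$. Pull-back along $\bar\rho$ is fully faithful on perverse sheaves, and its image is closed under subobjects \cite[4.2.5, 4.2.6]{BBD}. Every regular Higgs field over $U$ has a pull-back lying in $\mathcal{U}$.

\smallskip
Step 1. \emph{Full faithfulness.}
If $W_A(F)=0$, then $SS(F)$ has no regular point over $U$. So $F=0$ by Proposition \ref{regular}, and $W_A$ is faithful.

Let $F=F_1\oplus F_2$, and let $N\subset W_A(F)$ be the graph of a map $W_A(F_1)\to W_A(F_2)$. Lift $N$ to a subobject of $G(F)$. Over $U$ this lift is the pull-back of some $F'\subset F$. The images of $W_A(F')\to W_A(F)/N$ and of $N\to W_A(F)/W_A(F')$ have no singular support in $\mathcal{U}$. So $W_A(F')=N$ by (\ref{test}). Then $F'\to F_1$ is an isomorphism, and $F'$ is the graph of the required map.

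\smallskip
Step 2. \emph{Descent.}
Let $N\in\cP$ and choose $G$ with $\Phi G=N$. Over $U$, put $F=\pH^{1-r}\bar\rho_*G$. Its pull-back is the largest subobject of $G$ that is constant along the fibers. Let $G'$ be the quotient. Since $H^1(\mathbb{P}^{r-1})=0$, we have
\begin{equation}\label{lowest}
\pH^{1-r}\bar\rho_*G'=0.
\end{equation}
We claim that $SS(G')\cap\mathcal{U}=\emptyset$.

Otherwise $SS(G')$ contains the pull-back of a component $Z$ of $\Nil$ whose general point is regular. The covectors on $U$ having some pull-back in $SS(G')$ form a closed conic isotropic set containing $Z$. Choose a regular $\theta\in Z$ near which both this set and $\Nil$ are smooth and equal to $Z$. Choose a test function $f$ at $\theta$. The vanishing cycles $\varphi=\varphi_{f\circ\bar\rho}\,G'$ then form a perverse sheaf supported on a single fiber $\mathbb{P}^{r-1}$.

Let $J:O\hookrightarrow\mathbb{P}^{r-1}$ be the open set of sections with $\theta^{n-1}s\neq0$. At these sections the covector $d(f\circ\bar\rho)$ lies in $\mathcal{U}$, and near it $SS(G')$ is the pull-back of $Z$. So by (A4), $G'$ is microlocally a nonzero multiple of the pull-back of a simple sheaf, and $\varphi|_O$ is a nonzero local system.

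By the choice of $A$, the complement of $O$ is a linear subspace of codimension at least two. So $O$ is simply connected, and $\pH^0J_!\C_O[r-1]=\C_{\mathbb{P}^{r-1}}[r-1]$. Therefore
$$H^{1-r}(\mathbb{P}^{r-1},\varphi)=Hom(\C_O[r-1],\varphi|_O)\neq0.$$
By (A1), this is the local Morse group of (\ref{lowest}) at $\theta$. This contradiction proves the claim.

\smallskip
Step 3. \emph{Essential surjectivity.}
Extend $F$ to $Coh_n$ by Lemma \ref{bounded}(1). A regular point of $SS(F)$ over $U$ has a pull-back in $SS(G)\cap\mathcal{U}\subset\Lambda$. Pull-back of covectors is injective over $U$, so this point is nilpotent. By Proposition \ref{regular}, $F\in\mathcal{C}$.

Let $G_0$ be $\pH^0$ of the extension by zero of $G(F)|_{\rho^{-1}U}$. It maps to $G(F)$ and to $G$. By Step 2, the kernels and cokernels of these maps have no singular support in $\mathcal{U}$. Let $N'\in\cP$ be the image of $\Phi G_0$ in $W_A(F)\oplus N$. By (\ref{test}), both projections from $N'$ are isomorphisms. So $N\cong W_A(F)$.
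\end{proof}

\subsection{Changing the number of points}

\begin{prop}\label{stable}
Let $A$ and $m$ be as above. For all large $j$, the functor $R^j:H_{m+nj}\md\to H_m\md$ is an equivalence.
\end{prop}

\begin{proof}
Take a reduced divisor $P$ of degree $j$, and let $B$ be the space of reduced divisors $D$ of degree $m$ disjoint from $P$. For large $j$, all the bundles $x(A,D)$ are good with respect to $A(-P)$. We compute $\mu_F$ along the family $x(A,D)$, $D\in B$, in two ways.

First use $A(-P)$. Then $\rho$ is smooth at these bundles, and $x(A,D)$ pulls back to $y(P,D)$. By Lemma \ref{cluster} and (A4), $x(A,D)$ is a smooth point of $\Nil$, and $\mu_F$ is identified with $R^jW_{A(-P)}(F)|_B$.

Next use $A$. Then $x(A,D)$ pulls back to $y(0,D)$, the zero covector at $D\in Conf_m$. Here $\rho$ need not be smooth, but Lemma \ref{pull} applies. Its condition on sequences holds by Lemma \ref{estimate}(2) and the uniqueness in Lemma \ref{Lambda}. The kernel of pull-back consists of the Higgs fields $s\circ u$. Since $s$ is cyclic, the determinant identity used in (\ref{charpoly}) shows that adding a nonzero $s\circ u$ changes the characteristic polynomial to first order. So these directions are not tangent to $\Nil$. Hence $\mu_F$ is also identified with $W_A(F)|_B$.

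Both identifications are natural in $F$ and locally canonical up to a scalar. So there is a rank one local system $\chi$ on $B$, independent of $F$, and a natural isomorphism
$$R^jW_{A(-P)}(F)|_B\cong\chi\otimes W_A(F)|_B.$$

We may assume that there is a nonzero $F$. Both local systems attached to $F$ extend to $Conf_m$, so $\chi$ and the isomorphism extend as well. Since $m$ is large, both roots of (\ref{hecke}) occur on every nonzero $H_m$-module, by Lemma \ref{det} and the relation $\Lambda^{n+1}=0$. So multiplication by $\chi(\sigma)$ preserves this pair of roots, and $\chi(\sigma)=1$. Hence tensoring with $\chi$ is an autoequivalence of $H_m\md$. The claim now follows from Proposition \ref{equiv}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{stable} and Lemma \ref{limit}, the modules over the degree $e$ part of $Sk_{GL_n}(C)$ are the $H_m$-modules, for large $m\equiv e$ modulo $n$. By Corollary \ref{global} and Proposition \ref{equiv}, this category is $\mathcal{C}$. Taking the product over $e$ gives the first equivalence.

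The stack $Bun_n$ is a torsor under the Picard stack of degree zero over a component of $Bun_{PGL_n}$. These components are indexed by $e$ modulo $n$. Since $\tr\theta=0$ on $\Nil$, each $F\in\mathcal{C}$ is locally constant along the orbits of the Jacobian. So each $\gamma\in H_1(C,\mathbb{Z})$ defines a natural automorphism $\gamma_F$ of $F$, and $F$ descends to $Bun_{PGL_n}$ exactly when all of these are trivial.

On the other side, let $\delta_\gamma$ be the closed loop $\gamma$ labeled by $\det$. Choose $j$ with $c-n<m-nj\leq c$, so that $R^jW_A$ is faithful by Lemma \ref{det}. On $R^jW_A(F)$, the element $\delta_\gamma$ acts by moving $p_1$ along $\gamma$. This moves $x(A(P),D)$ along the loop $\gamma$ in its Jacobian orbit. By Lemma \ref{cluster} and (A4), $\delta_\gamma$ and $W_A(\gamma_F)$ differ by a character of $H_1(C,\mathbb{Z})$ that is independent of $F$.

Tensoring $F$ with the pull-back of a rank one local system under $\det:Bun_n\to Pic^e(C)$ multiplies $\gamma_F$ by the $n$-th power of its monodromy. So after composing $W_A$ with such a twist, the character is trivial. The second equivalence now follows from Lemma \ref{limit}.
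\end{proof}

\begin{proof}[Proof of Corollary \ref{algebra}]
Take $e$ divisible by $n$ and $D=0$ in Lemma \ref{cluster}. The Higgs bundle $x(A(P),0)$ maps to $x_0$. So the local Morse group functor at $x_0$ corresponds to evaluation of a module on the empty configuration. By the Yoneda lemma, its endomorphisms are those of the empty configuration, and these form the skein algebra.
\end{proof}

\appendix

\section{Microlocal sheaf theory}\label{micro}

A sheaf means a locally bounded complex of sheaves of $\C$-vector spaces that is locally constant along the strata of a complex stratification. The stratification is algebraic, except in the local models of Section \ref{rankone}. No finiteness is assumed on stalks, so these sheaves are weakly constructible in the sense of \cite{KS}. On a smooth stack, all notions are defined through charts.

\smallskip
(A1) \cite[\S8.5, \S8.6, \S10.3]{KS}. The singular support of a sheaf is a conic complex Lagrangian. Vanishing cycles $\varphi_f$, suitably shifted, are $t$-exact and commute with proper direct images, and $\varphi_fF$ is supported where $df\in SS(F)$.

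Let $p$ be a smooth point of a conic Lagrangian containing $SS(F)$. A \emph{test function} at $p$ is a function $f$ such that the graph of $df$ meets this Lagrangian transversally at $p$. The stalk of $\varphi_fF$ is the \emph{local Morse group}. It vanishes exactly when $p\notin SS(F)$. Consequently, the singular support of a perverse sheaf is the union of those of a subobject and the quotient, and $SS(F)=\bigcup_iSS(\pH^iF)$.

\smallskip
(A2) \cite[3.7.9, 5.5.5, 10.3.18]{KS}. For a complex vector bundle $E$, the shifted Fourier--Sato transform is a $t$-exact equivalence between monodromic sheaves on $E$ and on $E^*$. It preserves singular supports under $T^*E\cong T^*E^*$. Its stalk at $\xi$ is, up to shift, the compactly supported cohomology of the half space $\Re\,\xi\leq0$ in the fiber.

\smallskip
(A3) \cite[6.2.4, 6.4.4]{KS}. Let $f:Y'\to Y$ be a map of manifolds and $(y',\eta)\in SS(f^*F)$. In local coordinates, there are sequences $y_i'\to y'$ and $(y_i,\theta_i)\in SS(F)$ with
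$$y_i\to f(y'),\qquad df_{y_i'}^*\theta_i\to\eta,\qquad |y_i-f(y_i')|\,|\theta_i|\to0.$$

\smallskip
(A4) \cite[6.6.1, \S7.2, \S7.5]{KS}. Let $\Lambda$ be a conic Lagrangian that is smooth near $p$, and let $K$ be a simple sheaf along $\Lambda$ at $p$. Any $F$ with $SS(F)\subset\Lambda$ near $p$ is a multiple of $K$ in the localized category $D^b(Y;p)$. The sheaf $\mu_F=\mu hom(K,F)$ is locally constant on $\Lambda$ near $p$, and its stalk is the local Morse group up to a shift. The germ $K$ is unique up to a shift and has only scalar automorphisms. So, with the shift fixed, the functor $F\mapsto\mu_F$ is locally canonical up to a scalar.

This functor is preserved by smooth pull-backs, closed embeddings and quantized contact transformations. It is therefore preserved by the Fourier--Sato transform, which becomes a Legendre transformation after taking the external product with $\C_{[0,\infty)}$; see \cite{DA}. We also need the following case.

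\begin{lemma}\label{pull}
Let $f:Y'\to Y$ be a map and $\Lambda\subset T^*Y$ a closed conic Lagrangian. Let $p\in\Lambda$ be a smooth point over $f(y')$, and put $p'=df_{y'}^*p$. Assume that no nonzero vector of $\ker df_{y'}^*$ is tangent to $\Lambda$ at $p$, and that every sequence in $\Lambda$ as in (A3) for $p'$ converges to $p$. Then for $SS(F)\subset\Lambda$, the local system $\mu_{f^*F}$ near $p'$ is the pull-back of $\mu_F$. The identification is natural in $F$ and canonical up to a scalar.
\end{lemma}

\begin{proof}
The first assumption says that $Y'\times_YT^*Y\to T^*Y$ is transverse to $\Lambda$. So by \cite[6.1.3, 6.1.9]{KS} there is a microlocal inverse image functor on germs at $p$ with singular support in $\Lambda$. It is computed as $f^*F'$, for a map $F'\to F$ that is an isomorphism at $p$, where $f$ is noncharacteristic for $F'$ and $p$ is the only point of $SS(F')$ pulling back to $p'$.

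The cone of $F'\to F$ has singular support in $\Lambda\cup SS(F')$, and this singular support avoids $p$. By the second assumption and (A3), $f^*F'\to f^*F$ is an isomorphism at $p'$. So near $p'$, the sheaf $f^*F$ depends functorially on the germ of $F$ at $p$. By transversality, this functor takes simple sheaves to simple sheaves \cite[7.5.13]{KS}. Now apply it to the isomorphism $K\otimes\mu_{F,p}\to F$, which holds on a neighborhood of $p$.
\end{proof}

\section{Skein categories}\label{skein}

Let $\mathcal{R}$ be the category of finite dimensional type one modules over $U_q(\mathfrak{gl}_n)$. We give it the ribbon structure coming from $U_q(\mathfrak{sl}_n)$, with $q^{1/n}=w$. Let $V$ be the standard module and $\Lambda^a$ its exterior powers. Let $V_\lambda$ be the simple module attached to a partition $\lambda$.

The twist on each simple module is a power of $w$, and on $V$ it is $w^{n^2-1}$. The braiding on $V\otimes V$ satisfies (\ref{hecke}). For $a\leq b$, the double braiding on the highest summand of $\Lambda^a\otimes\Lambda^b$ is $w^{2a(n-b)}$. The object $\det=\Lambda^n$ has trivial twist and braids trivially with every object. Trivializing it gives the ribbon category for $SL_n$.

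The skein category $Sk_{GL_n}(C)$ has as objects finite sets of framed points of $C$ labeled by objects of $\mathcal{R}$. Its morphisms are linear combinations of labeled ribbon graphs in $C\times[0,1]$, modulo the relations that hold in a ball. It is graded by the total degree of the labels. The category $Sk_{SL_n}(C)$ is defined in the same way. By \cite{Cooke}, these categories are the factorization homology $\int_C$ of the ribbon categories. A \emph{module} is a covariant linear functor to vector spaces. Using contravariant functors instead amounts to reversing the orientation of $C$.

Let $H_m$ be the group algebra of the framed braid group of $C$ on $m$ strands, modulo three relations supported in a disc. A full turn of one frame equals $w^{n^2-1}$, a half twist satisfies (\ref{hecke}), and the antisymmetrizer on $n+1$ strands is zero.

Let $\mathcal{R}^+\subset\mathcal{R}$ consist of the polynomial representations. By quantum Schur--Weyl duality \cite{Jimbo}, $End(V^{\otimes m})$ is the quotient of $\mathcal{H}_m$ by that antisymmetrizer. So, up to sums and summands, $\mathcal{R}^+$ is the free balanced braided category on $V$ modulo the same three relations. Hence $H_m$-modules are the modules over the degree $m$ part of $\int_C\mathcal{R}^+$. In particular, they can be evaluated on any configuration labeled by polynomial representations of total degree $m$. Inserting $\det$ at a fixed point $p\in C$ defines an exact functor
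$$R:H_{m+n}\md\to H_m\md.$$
Up to isomorphism it does not depend on $p$.

\begin{lemma}\label{limit}
The category of modules over the degree $e$ part of $Sk_{GL_n}(C)$ is the inverse limit of the categories $H_{e+nj}\md$ along $R$. The category $Sk_{SL_n}(C)\md$ is the product, over $e$ modulo $n$, of the full subcategories on which all closed loops labeled by $\det$ act trivially.
\end{lemma}

\begin{proof}
The monoid $\mathbb{N}$ acts centrally on $\mathcal{R}^+$ through $\det$, and $\mathcal{R}=\mathcal{R}^+\otimes_{\mathbb{N}}\mathbb{Z}$. Factorization homology commutes with relative tensor products, and on commutative monoids it is the tensor with the space $C$ \cite{AF}. So $\int_C\mathbb{N}$ is the fundamental groupoid of $\coprod_jSym^jC$, and $\int_C\mathbb{Z}$ is its group completion. Since $C$ is connected, the completion is obtained by inverting $p$. Hence $\int_C\mathcal{R}$ is the direct limit of $\int_C\mathcal{R}^+$ along insertion of $\det$ at $p$. This gives the first statement.

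Similarly, modules over $Sk_{SL_n}(C)$ are modules over $Sk_{GL_n}(C)$ that are equivariant under $\int_C\mathbb{Z}$. This groupoid has $\pi_0=\mathbb{Z}$, which shifts the degree by $n$, and $\pi_1=H_1(C,\mathbb{Z})$, which acts by closed loops labeled by $\det$. This gives the second statement.
\end{proof}

\end{document}
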